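# Lie groups whose asymptotic cones are affine buildings

Claude

*Autonomous unpublished manuscript*

## Abstract

The asymptotic cones of a symmetric space of non-compact type are affine buildings. We determine when the converse holds for homogeneous spaces, by classifying the connected Lie groups that have an asymptotic cone homeomorphic to an irreducible, everywhere branching Euclidean building of dimension at least two. In every type but one, such a group is quasi-isometric to a symmetric space. In type $\tilde A_2$ there is one example $S_D$ for every real division algebra $D$, associative or not. Over any valued real closed field, $S_D$ yields an affine $\Lambda$-building. This gives continuous families of homogeneous spaces of dimensions $14$ and $26$ all of whose asymptotic cones are exotic buildings. The topology of a single cone determines $S_D$ up to isomorphism, and no non-classical $S_D$ is quasi-isometric to a finitely generated group.

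## 1 Introduction and main results

Buildings describe the large-scale geometry of symmetric spaces. Mostow used the spherical building at infinity to prove his rigidity theorem. Kleiner and Leeb [KL] showed that the asymptotic cones are Euclidean buildings, and deduced the rigidity of quasi-isometries. Kramer and Tent [KT] described these cones as quotients $G(\mathbb F)/G(O)$, where $O$ is a valuation ring of a real closed field $\mathbb F$. Appenzeller [App24, App26] proved that for semisimple $G$ with reduced root system, every such quotient is an affine $\Lambda$-building.

It is natural to ask whether this property characterizes symmetric spaces among homogeneous spaces. In dimension one it does not, since the cones of any negatively curved homogeneous space are trees. In higher dimension, Leeb [Lee] proved a converse under curvature assumptions: a locally compact, geodesically complete CAT(0) space whose Tits boundary is a connected thick irreducible spherical building is a symmetric space or a Euclidean building. We answer the question for all connected Lie groups, with no curvature assumption. The answer contains an unexpected family.

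### 1.1 The building $\mathcal B_D$

A *real division algebra* is a space $D=\mathbb R^d$, $d\ge1$, with a bilinear product without zero divisors. Two such algebras are *isotopic* if there are linear bijections $f,g,h$ between them with $h(xy)=f(x)g(y)$. Let $N_D$ be the group of symbols $n(a,b,c)$ with $a,b,c\in D$ and
$$n(a,b,c)\,n(a',b',c')=n(a+a',\,b+b',\,c+c'+ab').$$
Let $S_D=N_D\rtimes\mathbb R_{>0}^2$, where $(\sigma,\tau)$ acts by $n(a,b,c)\mapsto n(\sigma a,\tau b,\sigma\tau c)$.

For $D=\mathbb R,\mathbb C,\mathbb H,\mathbb O$ this is the Iwasawa group $AN$ of $\operatorname{SL}_3(\mathbb R)$, $\operatorname{SL}_3(\mathbb C)$, $\operatorname{SL}_3(\mathbb H)$, $E_{6(-26)}$. We call $D$ *exotic* if it is isotopic to none of these four.

**Theorem 4.1.** *Let $\mathbb F\supseteq\mathbb R$ be a real closed field with an order compatible valuation, value group $\Lambda\neq0$ and valuation ring $O$. For every real division algebra $D$, the quotient $S_D(\mathbb F)/S_D(O)$ is an affine $\Lambda$-building of type $\tilde A_2$.*

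### 1.2 The classification

A Euclidean building is *fully branching* if the spherical building of germs at every point is thick. The cones of symmetric spaces of non-compact type have this property. Every connected Lie group, and hence every homogeneous Riemannian manifold, is quasi-isometric to a *triangulable* group, meaning a closed connected group of real upper triangular matrices [Cor08].

**Theorem 6.1.** *For a triangulable group $S$ the following are equivalent.*

1. *Some asymptotic cone of $S$ is homeomorphic to a fully branching irreducible Euclidean building of dimension at least $2$.*
2. *Every asymptotic cone of $S$ is bilipschitz to such a building.*
3. *$S$ is isomorphic to the Iwasawa group $AN$ of a simple Lie group of real rank at least $2$, or to $S_D$ for an exotic real division algebra $D$.*

### 1.3 Rigidity

**Theorem 7.1.** *If some asymptotic cone of $S_D$ is homeomorphic to some asymptotic cone of $S_{D'}$, then $D'$ is isotopic to $D$ or to its opposite algebra, and $S_D\cong S_{D'}$.*

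**Theorem 7.2.** *If $D$ is exotic, then $S_D$ is not quasi-isometric to any finitely generated group. In particular it is not quasi-isometric to a symmetric space.*

Division algebras form an open subset of the space $\mathbb R^{d^3}$ of structure constants, and isotopy classes have dimension at most $3d^2-2$. So almost every small perturbation of $\mathbb H$ or $\mathbb O$ is exotic. The groups $S_D$ of dimensions $14$ and $26$ therefore depend on at least $18$ and $322$ parameters, and the topology of the cones detects these parameters.

### 1.4 Related work

Exotic two-dimensional buildings are well known. Van Maldeghem [VM] built them from valued planar ternary rings, and non-discrete versions appear in [SVM, BK]. What is new here is that exotic buildings occur as cones of Lie groups, together with Theorems 6.1, 7.1 and 7.2.

Our model for $\mathcal B_D$ adapts the space of norms (see [Par]) to the valuated matroids of Dress and Wenzel [DW]. The link between valuated matroids and buildings goes back to Dress and Terhalle [DT]. The idea of recovering real algebraic data from a cone by the transfer principle is from [KT].

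## 2 Real closed fields, buildings and cones

### 2.1 Valuations

Let $\mathbb F\supseteq \mathbb R$ be real closed, with an order compatible valuation $v$ onto $\Lambda\ne 0$. Then $\Lambda$ is divisible, and the residue field $k$ is a real closed field containing $\mathbb R$.

If $V$ is a Euclidean space and $x\in V\otimes\mathbb F$, we put $|x|=(-v)(\|x\|)\in\Lambda\cup\{-\infty\}$. Then $|x+y|\le\max\{|x|,|y|\}$.

We often use the *transfer principle*: a first-order sentence with real parameters holds over $\mathbb R$ if and only if it holds over any given real closed extension.

### 2.2 Affine $\Lambda$-buildings

By [BSS, Theorem 3.1], a set with an atlas of injective charts from the model apartment is an affine $\Lambda$-building if the following hold.

- **(A1)** The atlas is stable under the affine Weyl group.
- **(A2)** Two apartments meet in a finite intersection of half-apartments, on which the transition map is given by the affine Weyl group.
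- **(A3)** Any two points lie in an apartment.
- **(A4)** Any two sectors have subsectors in a common apartment.
- **(TI)** The induced distance satisfies the triangle inequality.
- **(EC)** If two apartments meet in a half-apartment, then their symmetric difference together with the wall is an apartment.

A *Euclidean building* of dimension $r$ is a metrically complete affine $\mathbb R$-building with its CAT(0) metric and maximal atlas [KL, Par]. Its apartments are its $r$-flats, and its covering dimension is $r$ [Kra]. We use two results of Kleiner and Leeb.

- **(KL1)** A homeomorphism between fully branching irreducible Euclidean buildings of dimension at least $2$ is a homothety [KL, Theorem 1.2.3].
- **(KL2)** A topologically embedded $r$-manifold in a Euclidean building of dimension $r$ is locally contained in a finite union of apartments [KL, §6.2].

### 2.3 Asymptotic cones of Lie groups

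Let $S$ be triangulable, with exponential radical $N$, Cartan subgroup $C$ and nilpotent quotient $M=S/N$. Then $S=NC$. The semisimple part of the action of $C$ defines an action of $M$ on $\mathfrak n=\bigoplus\mathfrak n_\chi$, by the scalar $e^{\chi}$ on $\mathfrak n_\chi$. Here $\chi\in\operatorname{Hom}(M,\mathbb R)$ and $\mathfrak n_0=\operatorname{Lie}(N\cap C)$.

Put $S_1=N\rtimes M$. By Cornulier [Cor08, Cor11], the cones of $S$ are bilipschitz to the corresponding cones of $S_1$ and have covering dimension $\dim M$. By Pansu [Pan], the cone of $M$ is a simply connected nilpotent Lie group of the same dimension, abelian only if $M$ is.

Fix a non-principal ultrafilter and scales $\lambda_j\to\infty$. The *Robinson field* $\mathbb F$ consists of the real sequences bounded by some $e^{R\lambda_j}$, modulo those bounded by every $e^{-R\lambda_j}$, both along the ultrafilter. It is real closed, with $|x|=\lim\log\|x_j\|/\lambda_j$ and $\Lambda=\mathbb R$.

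**Lemma 2.1.** *Let $Y$ be the cone of $S_1$, and let $\mathbb A\subseteq Y$ be the cone of $M$. The group $N(\mathbb F)$ acts isometrically on $Y$, we have $Y=N(\mathbb F).\mathbb A$, and there is an $N(\mathbb F)$-invariant continuous retraction $\pi\colon Y\to\mathbb A$. The element $\exp\sum x_\chi$ fixes $z\in\mathbb A$ if and only if $|x_\chi|\le\chi(z)$ for all $\chi$.*

*Proof.* By the theorem of Guivarc'h and Osin on the exponential radical (see [Cor08]), the length of $nm$ is comparable to $\log(1+\|\log n\|)$ plus the length of $m$. Sequences of length $O(\lambda_j)$ act on $Y$ by left translation, and negligible sequences in $N$ act trivially. The projection $S_1\to M$ induces $\pi$. The last claim follows from $m^{-1}(\exp\sum x_\chi)m=\exp\sum e^{-\chi(m)}x_\chi$. ∎

## 3 Definition of the building $\mathcal B_D$

### 3.1 The plane

Let $\mathbb F$ be as in Section 2.1 and put $D_{\mathbb F}=D\otimes\mathbb F$. By compactness, $\|xy\|/(\|x\|\|y\|)$ lies between two positive real constants. The transfer principle gives
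$$|xy|=|x|+|y|\qquad(x,y\in D_{\mathbb F}).$$

The projective plane $P=P(D_{\mathbb F})$ has *affine points* $(x,y)\in D_{\mathbb F}^2$ and *ideal points* $(m)$, for $m\in D_{\mathbb F}\cup\{\infty\}$. Put $\pi_m(x,y)=y-mx$ and $\pi_\infty(x,y)=x$. The lines are the fibres of $\pi_m$, each completed by $(m)$, and the set of ideal points.

The group $S_D(\mathbb F)$ acts on $P$, fixing $(\infty)$, by
$$n(a,b,c)\colon\ (x,y)\mapsto(x+b,\,y+ax+c),\quad (m)\mapsto(m+a),$$
$$(\sigma,\tau)\colon\ (x,y)\mapsto(\tau x,\sigma\tau y),\quad (m)\mapsto(\sigma m).$$

### 3.2 A determinant

There is no determinant over $D_{\mathbb F}$, but there is a substitute for its valuation. For finite $m,m'$ put $[m,m']=|m-m'|$ and $[m,\infty]=[\infty,m]=0$. Put $[\infty,\infty]=-\infty$.

A non-zero vector $u=(x,y)$ has a unique slope $m(u)$ with $\pi_{m(u)}(u)=0$. Let $\ell(u)=|x|$ if $x\neq0$, and $\ell(u)=|y|$ otherwise. Then
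$$|\pi_m(u)|=\ell(u)+[m(u),m].\tag{3.1}$$

For an affine point $e$ and a point $p\neq e$, let $(\ell_e(p),m_e(p))$ be $(\ell(p-e),m(p-e))$ if $p$ is affine, and $(0,m)$ if $p=(m)$. Define
$$\delta(e,p,q)=\ell_e(p)+\ell_e(q)+[m_e(p),m_e(q)].$$
Put $\delta=-\infty$ on triples of ideal points and on triples with a repetition.

For a triangle $B=(p_1,p_2,p_3)$ and a point $p$, let
$$c_i(p)=\delta(B\text{ with $p_i$ replaced by }p)-\delta(B).$$

**Lemma 3.1.** *This defines a symmetric function $\delta$ on $P^3$, equal to $-\infty$ exactly on collinear triples. Moreover:*

1. *If $q,r$ and $q',r'$ span the same line, then $\delta(\cdot,q,r)$ and $\delta(\cdot,q',r')$ differ by a constant.*
2. *For every triangle $B$ and all $p,q,r$, we have $\delta(p,q,r)\le\max_i\{c_i(p)+\delta(p_i,q,r)\}$.*

*Proof.* Symmetry is clear when at most two points are affine. For three affine points, (3.1) gives $\delta(e,p,q)=\ell(p-e)+|\pi_m(q)-\pi_m(e)|$ with $m=m(p-e)$. This is symmetric in $e$ and $p$, since $\pi_m(e)=\pi_m(p)$.

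For every point $e$, the function $\delta(e,p,q)$ has the form $h(p)+h(q)+[\kappa(p),\kappa(q)]$, where $\kappa$ labels the lines through $e$. For affine $e$ this is the definition. For $e=(m)$, take $(h,\kappa)=(0,\pi_m(p))$ at affine $p$, and $(h,\kappa)=([m,m'],\infty)$ at $(m')$.

The four-point condition for ultrametrics now shows that the maximum of
$$\delta(e,p,q)+\delta(e,r,s),\qquad\delta(e,p,r)+\delta(e,q,s),\qquad\delta(e,p,s)+\delta(e,q,r)$$
is attained at least twice. Taking $e,p,q$ collinear gives (1), one point at a time.

A function whose support is the set of bases of a matroid, and which satisfies these three-term relations, is a valuated matroid ([DW], [Mur, §5.2]). Statement (2) is its exchange axiom. The implication concerns linear inequalities between finitely many values, so it passes from $\mathbb R$ to any divisible $\Lambda$. ∎

### 3.3 Norms

For a triangle $B$ and $\lambda\in\Lambda^3$, let
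$$f_{B,\lambda}(p)=\max_i\{\lambda_i+c_i(p)\}.$$
We call these functions $P\to\Lambda$ *norms*, and we let $\mathcal B_D$ be the set of norms modulo constants. Since $f_{B,\lambda}(p_i)=\lambda_i$, each triangle gives an injective map $\Lambda^3/\Lambda\to\mathcal B_D$, with image $\mathbb A_B$. The atlas consists of these maps composed with the full affine Weyl group of type $A_2$.

For a norm $f$ put $\delta_f(p,q,r)=\delta(p,q,r)-f(p)-f(q)-f(r)$. A triangle is *$f$-maximal* if it maximizes $\delta_f$.

**Lemma 3.2.** *Let $f$ be a norm, $B$ a triangle and $p$ a point.*

1. *$f(p)\le\max_i\{f(p_i)+c_i(p)\}$.*
2. *$f\in\mathbb A_B$ if and only if $B$ is $f$-maximal.*
3. *If $B$ is $f$-maximal, then $p$ can replace some $p_i$ with $c_i(p)\ne-\infty$ so that the result is $f$-maximal.*
4. *Every flag lies in an $f$-maximal triangle.*

*Proof.* Suppose $f\in\mathbb A_B$. Lemma 3.1(2) gives $\delta_f(p,q,r)\le\max_i\delta_f(p_i,q,r)$. Applying this three times shows that $B$ is $f$-maximal. If $f(p)=f(p_i)+c_i(p)$, then replacing $p_i$ by $p$ leaves $\delta_f$ unchanged. In particular, every point $p$ lies in an $f$-maximal triangle $(p,q,r)$.

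Applying Lemma 3.1(2) to this triangle and an arbitrary $B$ gives (1). If $B$ is $f$-maximal, the reverse of inequality (1) holds by maximality, so $f\in\mathbb A_B$. This proves (2) and (3).

Given a flag $(p,L)$, choose an $f$-maximal triangle $(p,q,r)$ and apply (3) to the point $L\cap qr$. This proves (4). ∎

## 4 Verification of the axioms for $\mathcal B_D$

**Theorem 4.1.** *The space $\mathcal B_D$ is an affine $\Lambda$-building of type $\tilde A_2$. The group $S_D(\mathbb F)$ acts transitively on it, with point stabilizer $S_D(O)$.*

### 4.1 Axioms (A1), (A2) and (A4)

Axiom (A1) holds by definition.

Let $B,B'$ be triangles, and put $c_{ji}=c_j(p_i')$, computed with respect to $B$. Three applications of Lemma 3.1(2) show that, after reordering $B'$,
$$\delta(B')-\delta(B)\le c_{11}+c_{22}+c_{33}.\tag{4.1}$$
For $f=f_{B,\lambda}$ we have $f(p_i')\ge\lambda_i+c_{ii}$. So $\delta_f(B')=\delta_f(B)$ holds exactly when (4.1) and these three inequalities are all equalities.

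By Lemma 3.2(2), either $\mathbb A_B\cap\mathbb A_{B'}$ is empty or (4.1) is an equality. Whenever (4.1) is an equality, the intersection is defined by
$$\lambda_j+c_{ji}\le\lambda_i+c_{ii}\qquad(i\neq j),\tag{4.2}$$
and the transition map is $\lambda_i\mapsto\lambda_i+c_{ii}$. This proves (A2).

Associate the flag $(p_1,p_1p_2)$ with the translates of the sector $\lambda_1\le\lambda_2\le\lambda_3$ in $\mathbb A_B$. Suppose $B'$ contains this flag, so that $p_1'=p_1$ and $p_2'\in p_1p_2$. Then $c_{ji}=-\infty$ for $j>i$, and (4.1) is an equality by Lemma 3.1(1). By (4.2), $\mathbb A_{B'}$ contains a subsector. Any two flags of a projective plane lie in a triangle, so (A4) follows.

### 4.2 Axioms (A3) and (TI)

Let $f,g$ be norms and put $u=f-g$. If $g\in\mathbb A_B$, then Lemma 3.2(1) gives
$$u(x)\le\max\{u(p_i)\colon c_i(x)\neq-\infty\}.\tag{4.3}$$
So $u$ attains its maximum at some point $p$. Choose an $f$-maximal triangle $(p,q,r)$ and let $L=qr$. Then $\delta_g(x,q,r)\le\delta_g(p,q,r)$ for all $x$.

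By Lemma 3.2(4), some $g$-maximal triangle has two vertices $q_1,q_2\in L$. By Lemma 3.1(1), the triangle $(p,q_1,q_2)$ is $g$-maximal as well. We may assume $u(q_1)\geq u(q_2)$. Then $q_1$ maximizes $u$ on $L$, by (4.3).

By Lemma 3.2(3), after possibly swapping $q$ and $r$, the triangle $(p,q_1,r)$ is $f$-maximal. For the same reason, $(p,y,r)$ is $g$-maximal for some $y\in\{q_1,q_2\}$. Now
$$\delta_g(p,y,r)=\delta_f(p,y,r)+u(p)+u(y)+u(r)\le\delta_g(p,q_1,r).$$
So $(p,q_1,r)$ is maximal for both norms, which proves (A3).

The distance in the model apartment is the sum of the absolute values of the three positive roots. By (4.3) and its analogue for $-u$, it equals $2\operatorname{osc}(u)$, where $\operatorname{osc}(u)=\max u-\min u$. This gives (TI).

### 4.3 Axiom (EC)

If (4.2) defines a half-apartment, exactly one $c_{ji}$ with $j\ne i$ is finite. After renumbering, $B'=(p_1,q,p_3)$, where $q$ is a third point of the line $p_1p_2$. Let $B''=(q,p_2,p_3)$.

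By (4.2), the apartments $\mathbb A_{B'}$ and $\mathbb A_{B''}$ meet $\mathbb A_B$ in the two half-apartments bounded by the wall $\lambda_1+c_1(q)=\lambda_2+c_2(q)$. The situation is symmetric in $p_1,p_2,q$, so (EC) follows.

### 4.4 The action

The group $N_D(\mathbb F)$ preserves $\delta$. For $g=(\sigma,\tau)$ put $s=|\sigma|$ and $t=|\tau|$. Let $j$ be $0$ on affine points, $t$ on ideal points of finite slope, and $s+t$ at $(\infty)$. Then
$$\delta(gp,gq,gr)=\delta(p,q,r)+s+2t-j(p)-j(q)-j(r),$$
so $g$ acts on norms by $(gf)(gp)=f(p)-j(p)$. This defines an action of $S_D(\mathbb F)$ by automorphisms of $\mathcal B_D$.

Let $B_0=((\infty),(0),(0,0))$ and $o=f_{B_0,0}$. Explicitly,
$$o(x,y)=\max\{0,|x|,|y|\},\qquad o((m))=\max\{0,|m|\},\qquad o((\infty))=0.$$
The elements $(\sigma,\tau)$ act transitively on $\mathbb A_{B_0}$. The group $N_D(\mathbb F)$ is transitive on the triangles containing $(\infty)$ and the ideal line. So the action on $\mathcal B_D$ is transitive by Lemma 3.2(4).

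**Lemma 4.2.** *Let $g=n(a,b,c)(\sigma,\tau)$ and $R=\max\{\pm s,\pm t,|a|,|b|,|c|\}$. Then $R\le\operatorname{osc}(o-go)\le6R$.*

*Proof.* At the points $(\infty)$, $(a)$, $(b,c)$, the function $o-go$ takes the values
$$s+t,\qquad t+\max\{0,|a|\},\qquad\max\{0,|b|,|c|\}.$$
It is at most $t$ at $(0)$ and at most $0$ at $(0,0)$. This gives the lower bound.

The group $N_D(O)$ fixes $o$. Hence $n(a,b,c)$ fixes the translate of $o$ with parameters $s=t=R$, and $\operatorname{osc}(o-n(a,b,c)o)\le4R$. The factor $(\sigma,\tau)$ contributes at most $2R$. ∎

So $g$ fixes $o$ exactly when $R=0$, that is, when $g\in S_D(O)$. This completes the proof of Theorem 4.1.

**Corollary 4.3.** *Every asymptotic cone of $S_D$ is bilipschitz to a fully branching Euclidean building of type $\tilde A_2$.*

*Proof.* Let $\mathbb F$ be the Robinson field. Sequences of length $O(\lambda_j)$ act transitively and isometrically on both the cone and $\mathcal B_D$. In both spaces the displacement of the base point is comparable to $R$. So the spaces are bilipschitz, and $\mathcal B_D$ is complete.

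For $0\neq x\in D$, the elements $n(x,0,0)$, $n(0,x,0)$, $n(0,0,x)$ fix exactly the half-apartments $s\ge0$, $t\ge0$, $s+t\ge0$ of $\mathbb A_{B_0}$. So all panels of one apartment of the germ building at $o$ are thick, and this building is thick. Transitivity gives the same at every point. ∎

## 5 From the cone to a spherical building

We use the notation of Section 2.3. Assume that $Y$ is homeomorphic to a fully branching irreducible Euclidean building $\mathcal B$ of dimension $r\geq2$, and identify the two spaces. Metric terms now refer to $\mathcal B$. Let $o\in\mathbb A$ be the base point.

**Lemma 5.1.** *Isometries of the cone are isometries of $\mathcal B$. The set $\mathbb A$ is an apartment, $M\cong\mathbb R^r$, and the cone of $M$ acts on $\mathbb A$ by translations.*

*Proof.* An isometry of the cone is a homothety of $\mathcal B$ by (KL1). If its ratio were not $1$, then it or its inverse would have an attracting fixed point. This is impossible for an isometry of the cone.

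Comparing covering dimensions gives $\dim M=r$. So $\mathbb A$ is a closed embedded copy of $\mathbb R^r$. By (KL2), Baire's theorem and invariance of domain, some open subset of $\mathbb A$ is a ball in an apartment. By homogeneity, $\mathbb A$ is locally convex and locally Euclidean. A closed, connected, locally convex subset of a complete CAT(0) space is convex. Hence $\mathbb A$ is an $r$-flat.

A connected nilpotent group of Euclidean isometries is abelian, and a transitive abelian one consists of translations. So the cone of $M$, and hence $M$, is abelian. ∎

We identify $M$ with $\mathbb A$, so that the weights are linear forms on a Euclidean space.

**Lemma 5.2.** *There is a Weyl chamber $c$ of $\mathbb A$ such that every weight of $\mathfrak n$ is a positive multiple of a root that is positive on $c$.*

*Proof.* Let $u=\exp x$ with $0\ne x\in\mathfrak n_\chi\otimes\mathbb F$. Since $\pi$ is invariant, Lemma 2.1 gives $\mathbb A\cap u\mathbb A=\{\chi\ge|x|\}$, and this set is fixed pointwise by $u$.

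Suppose $\chi=0$ and take $|x|>0$. Then $u$ commutes with $M$, so it has constant displacement on $\mathbb A$. The flats $\mathbb A$ and $u\mathbb A$ are then parallel and disjoint, which contradicts $\dim\mathcal B=r$. So $\chi\neq0$, and by (A2) it is proportional to a root.

Let $z\in\mathbb A$ satisfy $\chi(z)<|x|$, and let $\bar z$ be its projection to the wall $\chi=|x|$. By (EC), $\bar z$ is the midpoint of $z$ and $uz$. It is therefore the unique fixed point of $u$ nearest to $z$.

We claim that non-zero commuting vectors of weights $\chi,\chi'$ satisfy $\langle\chi,\chi'\rangle\ge0$. Scale them over $\mathbb F$ to $x,x'$ with $|x|=|x'|=1$, and suppose $\langle\chi,\chi'\rangle<0$. Choose $z$ with $\chi'(z)=1$ and $\chi(z)<1$. Then $\exp x'$ fixes $z$ and commutes with $u$, so it fixes $\bar z$. But $\chi'(\bar z)<1$, a contradiction.

Now suppose $\sum t_i\chi_i=0$ for some weights $\chi_i$ and some $t_i>0$. The weights in the span of the $\chi_i$ define a nilpotent subalgebra, whose centre contains a vector of some weight $\chi$. By the claim, all $\langle\chi,\chi_i\rangle\ge0$. They must then all vanish, so $\chi=0$, which is impossible.

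Hence all weights are positive on some regular vector. Let $c$ be its chamber. ∎

Let $\Sigma$ be the spherical Coxeter complex of $\mathbb A$. For a simplex $p$ of $\Sigma$, let $N_p$ be the subgroup of $N$ with Lie algebra $\bigoplus_{\chi|_p\ge0}\mathfrak n_\chi$. For a real closed field $k\supseteq\mathbb R$, define
$$\Delta(k)=(N(k)\times\Sigma)/\!\sim,\qquad(n,p)\sim(n',p)\iff n^{-1}n'\in N_p(k).$$

**Proposition 5.3.** *The germ building of $\mathcal B$ at $o$ is $\Delta(k)$, where $k$ is the residue field of $\mathbb F$. Consequently $\Delta(k')$ is a thick building with apartment $\Sigma$, for every real closed $k'\supseteq\mathbb R$.*

*Proof.* By Lemmas 2.1 and 5.2, every element of $N(\mathbb F)$ fixes a subsector of $c$.

A chamber germ at $o$ and the chamber $c$ at infinity lie in a common apartment [Par]. So the germ lies in a sector of direction $c$. The tip of this sector lies in some $n\mathbb A$, and then the whole sector does. As $o\in n\mathbb A$, we have $n\in N(O)$. Thus every germ has the form $np$ with $n\in N(O)$ and $p\in\Sigma$, and $p$ is determined by $\pi$.

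An element $\exp\sum x_\chi$ of $N(O)$ fixes the germ $p$ if and only if $|x_\chi|<0$ for all $\chi$ negative on $p$. This says that its reduction lies in $N_p(k)$, and proves the first claim.

For a finite Coxeter group, the axioms of a thick building involve only galleries of bounded length. So they are first-order, and the transfer principle gives the second claim. ∎

Put $\Delta=\Delta(\mathbb R)$. For a positive root $\alpha$, let $\mathfrak n_{(\alpha)}$ be the sum of the weight spaces on the ray $\mathbb R_{>0}\alpha$, and put $N_\alpha=\exp\mathfrak n_{(\alpha)}$.

**Lemma 5.4.** *Let $p$ be a panel of $\Sigma$ in the wall of $\alpha$. The group $N_p$ acts on the chambers containing $p$ through the projection $N_p\to N_\alpha$. The group $N_\alpha$ fixes one of them and is simply transitive on the others. In particular, $N_\alpha\neq1$ is the root group of $\alpha$ in $\Delta$.*

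*Proof.* Let $d^\pm$ be the chambers of $\Sigma$ at $p$, with $\pm\alpha>0$ on $d^\pm$. Then $N_{d^+}=N_p$, and $N_{d^-}$ is the kernel of the projection. This gives the first two claims. Applied to the other walls, they show that $N_\alpha$ fixes every chamber containing a panel of $\Sigma$ on which $\alpha>0$. ∎

## 6 The classification

**Theorem 6.1.** *Conditions (1), (2) and (3) of Section 1.2 are equivalent.*

Condition (3) implies (2) by [KL] and Corollary 4.3, and (2) implies (1). Assume (1). We first identify $S_1$, and then show that $S\cong S_1$.

### 6.1 Dimension at least three

Let $r\ge3$. By Tits' theorem, all the buildings $\Delta(k)$ are Moufang; see [AB] for this and the standard facts used below. The group $G^\dagger$ generated by the root groups of $\Delta$ is simple and has trivial centralizer in $\operatorname{Aut}\Delta$.

An element of a root group is uniquely determined by the image of one chamber. This holds in every $\Delta(k)$, so by Beth's definability theorem each root group is a semialgebraic family of automorphisms of $\Delta$.

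Let $H$ be the real algebraic group of automorphisms of $N$ preserving every $N_\alpha$. It acts on $\Delta$ and contains $M$. An element of $G^\dagger$ fixing $\Sigma$ pointwise induces a semialgebraic, hence continuous, automorphism of $N$, so it lies in $H$.

By the Bruhat decomposition, $G=G^\dagger H$ is a finite union of sets $N\dot wHN$. It is therefore a semialgebraic group, and so a Lie group [Pil]. Every non-trivial normal subgroup of $G$ contains $G^\dagger$. Hence $G^\circ$ is semisimple with trivial centre, and $G^\circ=G^\dagger$ is a simple Lie group.

The subgroup $N=[S_1,S_1]$ is unipotent. Its normalizer in $G^\circ$ is the stabilizer $B$ of $c$. By [BT], there is a parabolic subgroup $Q\supseteq B$ whose unipotent radical $U$ contains $N$. Now $N$ has finitely many orbits on $G^\circ/B$, hence on $G^\circ/Q$. So $\dim N\ge\dim G^\circ/Q=\dim U$, which gives $N=U$ and $B=Q$.

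Suppose a Levi factor of $Q$ had a restricted root $\gamma$. By irreducibility, there is a Weyl group element $w$ such that $w^{-1}\gamma$ is not a root of $Q$. The root group of $\gamma$ then moves $wQ$ through infinitely many points, all fixed by the split centre of the Levi factor. This centre contracts $U$, so these points lie in distinct $U$-orbits. This is a contradiction, so $Q$ is minimal.

Counting the subgroups containing $B=Q$ shows that $G^\circ$ has real rank $r$. The group $M\subseteq Q$ has dimension $r$ and acts on $\mathfrak n$ faithfully and diagonalizably over $\mathbb R$. Its image in $\operatorname{Ad}(Q)|_{\mathfrak n}$ is therefore conjugate to that of the Iwasawa factor $A$. Hence $S_1\cong AN$.

### 6.2 Dimension two: the weights

Now $\Delta$ is a thick generalized $n$-gon with $n\geq3$. List the positive roots in cyclic order as $\gamma_0,\dots,\gamma_{n-1}$, starting from either simple root. Let $N^i$ be the group generated by $N_{\gamma_i},\dots,N_{\gamma_{n-1}}$.

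**Lemma 6.2.** *Let $1\ne u\in N_{\gamma_0}$ and $1\le i\le n-1$, and put $K=uN^iu^{-1}\cap N^{n-i}$. The projections $K\to N_{\gamma_i}$ and $K\to N_{\gamma_{n-i}}$ are surjective and have the same kernel. In particular,*
$$\operatorname{pr}\circ\operatorname{Ad}(u)\colon\ \mathfrak n_{(\gamma_{n-1})}\to\mathfrak n_{(\gamma_1)}\quad\text{is bijective.}\tag{6.1}$$

*Proof.* Let $e$ be the vertex of $c$ on the wall of $\gamma_0$. Let $\Sigma^-$ be the half-apartment $\gamma_0\le0$, and let $p_i\in\Sigma^-$ be the vertex at distance $i$ from $e$. Then $N_{p_i}=N^i$. The vertices $up_i$ and $p_{n-i}$ are opposite in the apartment $\Sigma'=\Sigma^-\cup u\Sigma^-$, and $K$ is their common stabilizer in $N$.

Let $\Sigma''$ be any apartment containing the half of $\Sigma'$ that runs from $up_i$ through $e$ to $p_{n-i}$. The group $N^1$ fixes all chambers at $e$ and is transitive on the vertices opposite $e$. So some element of $N^1$ maps $\Sigma'$ to $\Sigma''$. It fixes their intersection, so it lies in $K$.

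Lemma 5.4 now gives both surjectivity claims. The kernels agree because the projection between opposite panels is $K$-equivariant. For $i=n-1$ we have $K=uN_{\gamma_{n-1}}u^{-1}$, which gives (6.1). ∎

Let $\alpha,\beta$ be any weights on the two simple rays. Write the reflections as $s_\alpha\beta=\beta+\kappa\alpha$ and $s_\beta\alpha=\alpha+\kappa'\beta$, so that $\kappa\kappa'=4\cos^2(\pi/n)$. Applying (6.1) to $u=\exp x$ with $0\ne x\in\mathfrak n_\alpha$ shows that $\kappa$ is a positive integer and that
$$(\operatorname{ad}x)^\kappa\colon\mathfrak n_\beta\to\mathfrak n_{s_\alpha\beta}$$
is bijective. The same holds for $\kappa'$. Hence $q=\kappa\kappa'$ is $1$, $2$ or $3$, and $n$ is $3$, $4$ or $6$.

If $n=3$, each ray carries one weight. The bracket $\mathfrak n_\alpha\times\mathfrak n_\beta\to\mathfrak n_{\alpha+\beta}$ is then the product of a real division algebra $D$, and $S_1\cong S_D$.

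If $n=4$ or $6$, the ratio of the lengths of $\alpha$ and $\beta$ can take only two values, which differ by the factor $q$. So we may choose notation such that $\alpha$ is the only weight on its ray, the other ray has weights among $\beta$ and $q\beta$, and
$$s_\alpha\beta=\alpha+\beta,\qquad s_\beta\alpha=\alpha+q\beta .$$
Put $V=\mathfrak n_\alpha$, $X=\mathfrak n_\beta$ and $Z=\mathfrak n_{q\beta}$. Exchanging the rays if necessary, we assume $X\neq0$ when $n=6$, and $Z\neq0$ when $n=4$.

We will show that the dimensions of the weight spaces determine the graded Lie algebra $\mathfrak n$, and that they are the multiplicities of a simple Lie group. The Iwasawa group of that Lie group also satisfies (1), so it is isomorphic to $S_1$.

### 6.3 Hexagons

For $0\neq v\in V$, the map $\operatorname{ad}v\colon X\to\mathfrak n_{\alpha+\beta}$ is bijective. So $\operatorname{ad}x$ is injective on $V$ for $x\ne0$, and $\dim V\le\dim X$.

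By (6.1), we have $\dim\mathfrak n_{\alpha+3\beta}=\dim V$, and the odd map
$$X\oplus Z\to\mathfrak n_{\alpha+3\beta},\qquad(x,z)\mapsto[z,v]+\tfrac16(\operatorname{ad}x)^3v$$
vanishes only at $0$. The Borsuk–Ulam theorem gives $\dim X+\dim Z\le\dim V$. Thus $Z=0$ and $\dim X=\dim V=:m$.

Apply Lemma 6.2 with $i=4$ to each simple root. It shows that the two remaining rays carry only the weights $\alpha+2\beta$ and $2\alpha+3\beta$, each with multiplicity $m$. It also shows that $\operatorname{ad}v\colon\mathfrak n_{\alpha+3\beta}\to\mathfrak n_{2\alpha+3\beta}$ is bijective.

Put $V_j=\mathfrak n_{\alpha+j\beta}$ for $0\le j\le3$. For $x\neq0$ the maps $\operatorname{ad}x\colon V_j\to V_{j+1}$ are bijective, because their composite is. Identify all $V_j$ with $V$ by means of one $x_0\ne0$.

Since $[X,X]=0$, each $x$ acts by the same endomorphism of $V$ at all three steps, and these endomorphisms commute. A common complex eigenvector embeds $X$ linearly in $\mathbb C$. So $m\le2$, and $X$ acts as a field $\mathbb K=\mathbb R$ or $\mathbb C$ on $V\cong\mathbb K$.

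The remaining brackets are $b\colon V_0\times V_3\to\mathfrak n_{2\alpha+3\beta}$ and $b'\colon V_1\times V_2\to\mathfrak n_{2\alpha+3\beta}$. Applying $\operatorname{ad}x$ to $[V_0,V_2]=0$ gives $b'(xv,w)+b(v,xw)=0$. Hence $b'=-b$, and $b(v,w)$ is a bijective linear function of the product $vw$. So $\mathbb K$ determines $\mathfrak n$, and we obtain the split group $G_2$ over $\mathbb R$ or $\mathbb C$.

### 6.4 Quadrangles

Put $V'=\mathfrak n_{\alpha+2\beta}$, $X'=\mathfrak n_{\alpha+\beta}$ and $Z'=\mathfrak n_{2\alpha+2\beta}$. By (6.1), for $v\neq0$ and $(x,z)\neq0$ the following maps are bijective:
$$\operatorname{ad}v\colon X\to X',\qquad(\operatorname{ad}v)^2\colon Z\to Z',\qquad\operatorname{ad}z+\tfrac12(\operatorname{ad}x)^2\colon V\to V'.$$
Let $l=\dim V$ and $m=\dim Z$.

**Step 1: the subalgebra $V\oplus Z\oplus V'\oplus Z'$.** Fix $z_0\neq0$ and identify $V'$ with $V$ by $v\mapsto[v,z_0]$. The quadratic map $v\mapsto[v,[v,z_0]]$ vanishes only at $0$. If $m=1$, it is a definite quadratic form, which determines the subalgebra.

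Let $m\geq2$. Since $[v,V']=Z'$ for $v\ne0$, the quadratic map induces an even submersion $S^{l-1}\to S^{m-1}$. For $m=2$ this forces $l=2$. For $m\ge3$, Browder's theorem [Bro] says that the fibre has the homotopy type of $S^1$, $S^3$ or $S^7$. In all cases $l=2m-2$ and $m\in\{2,3,5,9\}$.

Put $\rho(z)v=[v,z]$. For $0\neq f\in(Z')^*$, the form $f([v,w])$ on $V\times V'$ is non-degenerate. Let $g$ be one of these forms, and write $f([v,w])=g(v,\rho'(f)w)$.

Since $[V,V]=0$, the Jacobi identity says that $g(v,\rho'(f)\rho(z)w)$ is symmetric in $v$ and $w$. The images of $\rho$ and $\rho'$ contain the identity. So $g$ is symmetric, all $\rho(z)$ and $\rho'(f)$ are self-adjoint, and every $\rho(z)$ commutes with every $\rho'(f)$. These operators are invertible when $z,f\neq0$.

A non-zero $\rho(Z)$-invariant subspace or quotient of $V$ has dimension at least $m$. As $l<2m$, the space $V$ is irreducible. By Schur's lemma, the image of $\rho'$ lies in $\mathbb R$, $\mathbb C$ or $\mathbb H$. So $m=2$ or $3$.

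- If $m=2$, both images are the field $\mathbb C$ acting on $V=\mathbb C$.
- If $m=3$, then $V=\mathbb H$, and the images consist of the right and left multiplications by three-dimensional subspaces containing $1$. Such subspaces are unique up to conjugation.

In both cases, self-adjointness determines $g$ up to a scalar (complex if $m=2$). So the subalgebra is unique, and we may use the following models, where $h\in V'$.

| $m$ | $V=V'$ | $Z=Z'$ | $[v,z]$ | $[v,h]$ |
|---|---|---|---|---|
| $1$ | $\mathbb R^l$ | $\mathbb R$ | $zv$ | $\langle v,h\rangle$ |
| $2$ | $\mathbb C$ | $\mathbb C$ | $zv$ | $vh$ |
| $3$ | $\mathbb H$ | $\operatorname{Im}\mathbb H$ | $z\bar v$ | $\operatorname{Im}(vh)$ |

If $X=0$, we obtain $\operatorname{SO}(2,l+2)$, $\operatorname{Sp}_4(\mathbb C)$ and $\operatorname{Sp}(2,2)$.

**Step 2: the space $X$.** Let $X\ne0$. Fix a unit vector $v_0\in V$, with $v_0=1$ if $m\geq2$. Identify $X'$ with $X$ by $\operatorname{ad}v_0$, and write $vx=[v,x]$.

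The remaining brackets are $b\colon X\times X\to Z$, $\;b'\colon X'\times X'\to Z'$ and $h\colon X\times X'\to V'$. The Jacobi identity gives
$$[v,h(x,y)]=b'(vx,y),\tag{6.2}$$
$$[v,b(x,y)]=h(x,vy)-h(y,vx).\tag{6.3}$$
Moreover, $v\mapsto h(x,vx)$ is bijective for $x\neq0$.

*The case $m=2$.* By (6.2), $h=b'$ is alternating and $h(vx,y)=vh(x,y)$. So $h(x,vx)=0$, a contradiction.

*The case $m=3$.* Taking $v=1$ shows that $h(y,x)=\overline{h(x,y)}$ and $b=2b'=2\operatorname{Im}h$. Put $\varepsilon_v(x,y)=h(vx,y)-vh(x,y)$. It is real by (6.2) and symmetric by (6.3). Also
$$b'(vx,vy)=\operatorname{Im}(vh(x,y)\bar v)+\varepsilon_v(x,y)\operatorname{Im}v$$
is alternating in $x$ and $y$, as is the first term on the right. So $\varepsilon_v=0$.

Since $h(x,x)\ne0$ for $x\neq0$, it follows that $X$ is an $\mathbb H$-vector space and $h$ is a definite Hermitian form. Its sign can be changed by negating $Z$, $V'$ and $Z'$. We obtain $\operatorname{Sp}(2,2+j)$ with $j=\dim_{\mathbb H}X$.

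*The case $m=1$.* Here $b'$ determines $h$ and $b=2b'$, and
$$b'(vx,wy)+b'(wx,vy)=2\langle v,w\rangle\,b'(x,y).$$
For $x\neq0$, the alternating form $(v,w)\mapsto b'(vx,wx)$ on $V$ is non-degenerate. So $l$ is even and $b'$ is symplectic.

An orthonormal basis $e_1,\dots,e_{l-1}$ of $v_0^\perp$ acts on $X$ by anticommuting symplectic maps with square $-1$. They generate a finite group, so they commute with some complex structure $J$ compatible with $b'$. Then the $T_i=Je_i$ are anticommuting Hermitian involutions. Hence $X$ is an orthogonal sum of half-spin modules, each of complex dimension $2^{l/2-1}$.

By non-degeneracy, the numbers $\langle T_ix,x\rangle$ never vanish simultaneously for $x\neq0$. If $l=2$, then $T_1=\pm1$.

If $l\ge4$, the eigenspaces $X_\pm$ of $T_1$ each have real dimension $\dim_{\mathbb C}X$. Fix a unit vector $x_+\in X_+$. For a unit vector $x_-\in X_-$, the vanishing of all these numbers at $x_++x_-$ imposes $l-2$ real linear conditions on $x_-$. Therefore
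$$2^{l/2-1}\le\dim_{\mathbb C}X\le l-2 .$$
So $l=4$ or $6$, and $X$ is a single half-spin module.

In each case the two choices of module are exchanged by $e_1\mapsto-e_1$. We obtain $\operatorname{SU}(2,2+j)$, $\operatorname{SO}^*(10)$ and $E_{6(-14)}$.

### 6.5 End of the proof

We have shown that $S_1$ is one of the groups in (3). Since $\mathfrak n_0=0$, we have $S=N\rtimes C$ with $C\cong M$. The actions of $C$ and $M$ differ by exponentials of nilpotent derivations $\nu$ that preserve the grading. It remains to show that every such $\nu$ vanishes.

Let $\alpha,\beta$ be adjacent simple roots. Apply (6.1) to the corresponding residue of rank two, and let $\varphi(x)$ be the determinant of that map for $u=\exp x$, where $x\in\mathfrak n_{(\alpha)}$. The polynomial $\varphi$ vanishes only at $0$ and is homogeneous for the dilations given by $M$. So it is proper.

It is also invariant under the unipotent group $\exp(\mathbb R\nu)$. The orbits of this group in $\mathfrak n_{(\alpha)}$ are therefore bounded, so $\nu=0$ on $\mathfrak n_{(\alpha)}$. For all the groups in (3), the spaces $\mathfrak n_{(\alpha)}$ with $\alpha$ simple generate $\mathfrak n$. Hence $\nu=0$ and $S\cong S_1$. ∎

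## 7 Rigidity

For $S_D$, the groups $N_p$ are the stabilizers of the points, lines and flags of the triangle $B_0$. So by Proposition 5.3, every germ building of a cone of $S_D$ is the flag complex of the plane $P(D_k)$. The germ of $c$ is the flag formed by $(\infty)$ and the ideal line.

Replacing $D$ by an isotope or by its opposite does not change $S_D$ up to isomorphism. We may therefore assume that all division algebras are unital.

**Theorem 7.1.** *If a cone of $S_D$ is homeomorphic to a cone of $S_{D'}$, then $D'$ is isotopic to $D$ or to its opposite, and $S_D\cong S_{D'}$.*

*Proof.* Let $k,k'$ be the two residue fields. By (KL1), the planes $P(D_k)$ and $P(D'_{k'})$ are isomorphic or dual. Passing to the opposite algebra dualizes the plane, so we may assume they are isomorphic.

By Albert's theorem [HP, Chapter VIII], the ring $D'_{k'}$ is isomorphic to a principal isotope of $D_k$. This isotope is a unital $k$-algebra that is $k$-linearly isotopic to $D_k$.

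The centre of this ring is a finite extension of both $k$ and $k'$. If it is algebraically closed, it is the whole ring, and $D\cong D'\cong\mathbb C$. Otherwise the ring isomorphism restricts to a field isomorphism $\theta\colon k'\to k$, and $\dim D=\dim D'=d$.

Let $\mu,\mu'\in\mathbb R^{d^3}$ be the structure constants. Then $\theta(\mu')\in\operatorname{GL}_d(k)^3.\mu$. Since $\theta$ preserves the order, $\theta(\mu')-\mu'$ is infinitesimal. By the transfer principle, $\mu'$ lies in the closure of $\operatorname{GL}_d(\mathbb R)^3.\mu$. The same holds with $\mu$ and $\mu'$ exchanged.

The frontier of a semialgebraic orbit consists of orbits of smaller dimension. So the two orbits coincide. ∎

**Theorem 7.2.** *If $D$ is exotic, then $S_D$ is not quasi-isometric to a finitely generated group.*

*Proof.* By Zorn's theorem $D$ is not alternative, so $P(D_k)$ is not Moufang. By the Skornyakov–San Soucie theorem [HP, Chapter VI], the ideal line is its only translation line, and dually for $(\infty)$. With (KL1), it follows that a homeomorphism of a cone maps the germ of $c$ at each point to the germ of $c$ at the image point.

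Call a geodesic ray *vertical* if it points to the barycentre of $c$. Geodesics in a Euclidean building with the same initial direction share an initial segment. So a ray is vertical exactly when its direction at every point is the barycentre of the germ of $c$. Hence homeomorphisms preserve vertical rays.

Suppose that $\phi\colon\Gamma\to S_D$ is a quasi-isometry from a finitely generated group, with quasi-inverse $\psi$. Put $a_R=(e^R,e^R)$ and
$$E_R=\psi\big(\{na_{-R}\colon\|\log n\|\le1\}\big).$$
Conjugation by $a_R$ expands $\mathfrak n$ by a factor of at least $e^R$. So $\#E_R\ge\epsilon e^R$ for some $\epsilon>0$. The elements of $E_R$ have length $O(R)$.

We claim that $\phi(E_R^{-1})$ lies within distance $o(R)$ of the ray $\{a_t\colon t\geq0\}$. Let $R_j\to\infty$ and $\gamma_j\in E_{R_j}$, and take the cone at the scales $R_j$. The maps $\phi\gamma_j^{-1}\psi$ induce a homeomorphism $g$ of the cone. The base point $o$ lies on the vertical ray from $y=\lim\phi(\gamma_j)$, and $g(y)=o$. Hence $g(o)=\lim\phi(\gamma_j^{-1})$ lies on the vertical ray from $o$. This proves the claim.

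So $E_R^{-1}$ is covered by $O(R)$ balls of radius $o(R)$ in $\Gamma$. This gives $\#E_R\le e^{o(R)}$, a contradiction. ∎

Every symmetric space is quasi-isometric to a finitely generated group, by Borel's theorem on uniform lattices. This gives the last assertion of Theorem 7.2 as stated in Section 1.3.

## 8 Beyond Lie groups

Our proof of Theorem 6.1 uses the solvable group acting on the cone, so it does not cover arbitrary locally compact groups. We also have not determined the quasi-isometries of $S_D$.

**Question 8.1.** Which compactly generated locally compact groups have cones that are irreducible buildings of dimension two?

**Question 8.2.** For exotic $D$, is every quasi-isometry of $S_D$ at bounded distance from an automorphism?
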